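# SUPERCRITICAL SHARPNESS, MONOTONIC MEASURES AND ANCHORED EXPANSION

Claude

*Autonomous unpublished manuscript*

Diskin, Easo, Radhakrishnan, Sudakov and Tassion [arXiv:2603.03257] proved that supercritical Bernoulli percolation is sharp on every transitive graph. We solve the corresponding problem for the random-cluster model, for every $q\ge1$ and with free or wired boundary conditions. On any transitive graph and at any supercritical parameter, the probability that a finite set is cut off from infinity decays exponentially in the size of its smallest cutset. The probability of a finite cluster with at least $n$ vertices decays exponentially in the isoperimetric profile. Consequently, the infinite clusters have anchored expansion when the graph is nonamenable, and they are transient when the graph is transient. The proofs use neither independence nor a Markov property, and they apply to general monotonic measures with finite energy.

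**1. Introduction.** Chen and Peres (2004) proved that anchored expansion passes from a graph to the infinite clusters of Bernoulli percolation with parameter close to 1. Their argument, which builds on Kesten (1982), compares two values of the parameter. At the first value, a family of disconnection events is disjoint, so its total probability is at most 1. At the second, each event is less likely by an exponential factor, and a union bound succeeds. In an appendix to that paper, Pete showed how to deduce anchored expansion from a tail bound for finite clusters.

The assertion that such tail bounds hold at every supercritical parameter is called *supercritical sharpness*. For Bernoulli percolation on $\mathbb Z^d$ it follows from Grimmett and Marstrand (1990) and Kesten and Zhang (1990). Hermon and Hutchcroft (2021) proved it for nonamenable transitive graphs, and Contreras, Martineau and Tassion (2024) for those of polynomial growth. Diskin, Easo, Radhakrishnan, Sudakov and Tassion (2026), cited below as DERST (2026), proved it for all transitive graphs.

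Less is known for dependent models. Duminil-Copin, Raoufi and Tassion (2019) established subcritical sharpness for the random-cluster model on transitive graphs. On the supercritical side, Pisztora (1996) described the model on $\mathbb Z^d$, $d\ge 3$, above a slab threshold. Bodineau (2005) identified that threshold with the critical point for $q=2$; see also Severo (2024) and, for related spin models, Gunaratnam et al. (2026). Hansen and Klausen (2026) record the case of general $q$ as open. We know of no published proof of supercritical sharpness on general transitive graphs for any $q>1$. The method of DERST (2026) explores clusters and uses the fact that the unexplored edges keep their law. When $q>1$, the closed boundary of an explored cluster weakens the measure around it.

Let $G=(V,E)$ be an infinite connected graph with degrees at most $D$, and let $o\in V$. Write $\partial Y$ for the edge boundary of $Y\subset V$. For finite $S\subset V$ and real $n>0$, put
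$$
\kappa(S)=\min\{|\partial Y|: S\subset Y,\ |Y|<\infty\},\qquad
\Phi(n)=\min\{|\partial Y|: n\le |Y|<\infty\}.
$$
The function $\Phi$ is the *isoperimetric profile*. We identify a configuration $\omega\in\{0,1\}^E$ with its set of open edges. We write $S\leftrightarrow T$ if an open path, possibly of length zero, joins $S$ to $T$. The open cluster of $o$ is denoted by $H$.

On a finite graph, the *random-cluster measure* gives $\omega$ a weight proportional to $(p/(1-p))^{|\omega|}q^{k(\omega)}$, where $k(\omega)$ is the number of clusters. Fix $q\ge1$. Let $\phi_p$ be either the free or the wired infinite-volume limit on $G$, and let $p_c=\inf\{p:\phi_p(o\leftrightarrow\infty)>0\}$ be the critical value for that choice.

THEOREM 1.1. *Let $G$ be transitive, $q\ge1$ and $p_c<p<1$. There is $c>0$ such that, for every finite $S\subset V$,*
$$
\phi_p(S\not\leftrightarrow\infty)\le e^{-c\kappa(S)}.
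$$

Closing a smallest cutset gives the lower bound $(1-p)^{\kappa(S)}$, so the exponent has the right order. For the Potts model with boundary color 1, at any temperature below the critical one, it follows that $S$ contains no spin of color 1 with probability at most $e^{-c\kappa(S)}$.

THEOREM 1.2. *Under the same hypotheses, there is $c>0$ such that, for all $n\ge1$,*
$$
\phi_p(n\le |H|<\infty)\le e^{-c\Phi(n)}.
$$
*If $G$ is transient, then also*
$$
\phi_p(H\text{ is finite and reaches distance }n\text{ from }o)\le e^{-cn}.
$$

For $q=1$ these are the bounds of DERST (2026), Theorem 1. We do not obtain the second bound on recurrent graphs.

The *anchored expansion constant* of an infinite cluster $H$ is
$$
\imath_E^*(H)=\lim_{n\to\infty}\inf\Big\{\frac{|\partial_HA|}{|A|}: o\in A,\ A\text{ is connected in }H,\ n\le|A|<\infty\Big\},
$$
where $\partial_HA$ is the set of open edges in $\partial A$.

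COROLLARY 1.3. *Under the hypotheses of Theorem 1.1, there is $c>0$ such that the following holds a.s. on the event that $H$ is infinite. For all large $n$, every set $A\ni o$ of $n$ vertices that is connected in $H$ satisfies*
$$
|\partial_HA|\ge \frac{c\,\Phi(n)}{\log(eDn/\Phi(n))}.
$$
*In particular, if $G$ is nonamenable, then $\imath_E^*(H)>0$, and simple random walk on $H$ has positive lower speed in the metric of $H$. If $G$ is transient, then so is $H$.*

For $q=1$, anchored isoperimetry is studied further by Diskin, Lichev, Radhakrishnan, Sudakov and Verhoeven (2026). All three of our results hold for general monotonic measures; see Theorems 2.1 and 4.1.

Section 2 adapts the comparison of Chen and Peres. We split the event $\{S\not\leftrightarrow\infty\}$ by asking, for each of $\ell$ suitably chosen balls, on which side of the cut it lies. This gives $2^\ell$ decreasing events. They are nearly disjoint at a first parameter, where each has probability at most about $2^{-\ell}$. At a second parameter each has probability at most about $2^{-a\ell}$, with $a>1$. Section 3 contains a deterministic count of connected sets, and Section 4 applies it to finite clusters.

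**2. Disconnection.** A measure $\mu$ on $\{0,1\}^E$ has *finite energy* if, for some $\alpha>0$,
$$
\alpha\le\mu(\omega_e=1\mid \omega|_F=\xi)\le1-\alpha
$$
for every edge $e$, every finite $F\subset E\setminus\{e\}$ and every $\xi\in\{0,1\}^F$. It is *monotonic* if these conditional probabilities increase with $\xi$. It *percolates uniformly* if
$$
\lim_{r\to\infty}\inf_{x\in V}\mu(B_r(x)\leftrightarrow\infty)=1,
$$
where $B_r(x)$ is the ball of radius $r$ about $x$.

For finite $F\subset E$ and $t\in[0,1]$, let $\mu_t^F$ be the probability measure on $\{0,1\}^F$ obtained by weighting the marginal of $\mu$ by $e^{t|\omega|}$. For $0<\varepsilon\le1$, say that $\nu$ is *$\varepsilon$-above* $\mu$ if, for every finite $F$, the marginal of $\nu$ on $F$ stochastically dominates $\mu^F_\varepsilon$.

THEOREM 2.1. *Let $G$ have bounded degree. Suppose that $\mu$ is monotonic, has finite energy and percolates uniformly, and that $\nu$ is $\varepsilon$-above $\mu$. Then there is $c>0$ such that $\nu(S\not\leftrightarrow\infty)\le e^{-c\kappa(S)}$ for every finite $S\subset V$.*

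PROOF OF THEOREM 1.1. We use the following standard facts [Grimmett (2006), Chapters 3, 4 and 10]. The measures $\phi_p$ are monotonic, have finite energy, are invariant under automorphisms and are tail trivial. In finite volume they increase with each edge parameter.

Choose $p_0\in(p_c,p)$ and $\varepsilon\le1$ with $p/(1-p)=e^\varepsilon p_0/(1-p_0)$. Under $\phi_{p_0}$ an infinite cluster exists a.s., so $\phi_{p_0}$ percolates uniformly by invariance. In a finite volume containing $F$, weighting by $e^{\varepsilon|\omega\cap F|}$ raises the parameter on $F$ from $p_0$ to $p$. The resulting measure is dominated by the one with parameter $p$ everywhere. In the limit, $\phi_p$ is $\varepsilon$-above $\phi_{p_0}$, and Theorem 2.1 applies. $\square$

We turn to Theorem 2.1. Fix a finite $\Lambda\subset V$, let $F$ be the set of edges with an end in $\Lambda$, and write $\mu_t=\mu_t^F$. Edges outside $F$ are regarded as closed. No constant below depends on $\Lambda$.

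For a strictly positive measure on $\{0,1\}^F$, monotonicity is equivalent to the FKG lattice condition [Grimmett (2006), Section 2.2]. Hence $\mu_t$ is monotonic, and it satisfies the FKG inequality even after conditioning on the states of some edges. Its one-edge conditional probabilities lie in $[\beta,1-\beta]$, where $\beta=\alpha/3$.

For a nonempty decreasing event $A$, define
$$
\Delta_t(A,e)=\mu_t(\omega_e=1)-\mu_t(\omega_e=1\mid A)\ge0,
$$
$$
\Delta_t(A)=\sum_{e\in F}\Delta_t(A,e)=-\frac{d}{dt}\log\mu_t(A).
$$
Let $d_A(\omega)$ be the least number of edges that must be closed to bring $\omega$ into $A$. The *$\eta$-thinning* of a configuration is obtained by closing each open edge independently with probability $\eta$.

The next lemma collects familiar estimates. Part (i) goes back to Grimmett and Piza (1997). For product measures, (iii) is a version of Grimmett (1999), Theorem 2.38.

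LEMMA 2.2. *Let $A$ be a nonempty decreasing event, and let $0\le t\le t+s\le1$.*

(i) $\Delta_t(A)\ge\mu_t[d_A]$.

(ii) *For $J\subset F$, we have $\sum_{e\in J}\Delta_t(A,e)\ge\beta^{|J|}\mu_t(\omega\cup J\notin A\mid A)$.*

(iii) $\mu_{t+s}(A)\le\mu_t(A)^{1+\beta s}$.

(iv) *The $s\beta^2$-thinning of $\mu_{t+s}$ dominates $\mu_t$.*

PROOF. (i) By FKG, there is a coupling $\omega'\subset\omega$ with $\omega'\sim\mu_t(\cdot\mid A)$ and $\omega\sim\mu_t$. Take expectations in $|\omega|-|\omega'|\ge d_A(\omega)$.

(ii) Let $O$ be the event that all edges of $J$ are open. The function $|\omega\cap J|-\mathbf 1_O$ is increasing, so FKG gives
$$
\mu_t(A)\sum_{e\in J}\Delta_t(A,e)\ge-\operatorname{Cov}(\mathbf 1_A,\mathbf 1_O)=\mu_t(O)\big(\mu_t(A)-\mu_t(A\mid O)\big).
$$
Now $\mu_t(O)\ge\beta^{|J|}$. By FKG again, $\mu_t(A\mid O)=\mu_t(\omega\cup J\in A\mid O)\le\mu_t(\omega\cup J\in A)$.

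(iii) Order the edges. Let $x_e$ and $y_e$ be the probabilities that $e$ is open given the earlier edges, under $\mu_t(\cdot\mid A)$ and $\mu_t$ respectively. Then $x_e\le y_e$. The relative entropy of Bernoulli$(x_e)$ with respect to Bernoulli$(y_e)$ is at most
$$
\frac{(y_e-x_e)^2}{y_e(1-y_e)}\le\frac{y_e-x_e}{\beta}.
$$
Since $y_e$ is increasing, $\mu_t[y_e\mid A]\le\mu_t(\omega_e=1)$. The chain rule for relative entropy therefore yields
$$
-\log\mu_t(A)\le\beta^{-1}\sum_e\mu_t[y_e-x_e\mid A]\le\beta^{-1}\Delta_t(A).
$$
Integrating this differential inequality proves (iii).

(iv) For a state $\xi$ of the edges preceding $e$, the derivative of $\mu_t(\omega_e=1\mid\xi)$ in $t$ is
$$
\operatorname{Cov}(\omega_e,|\omega|\mid\xi)\ge\operatorname{Var}(\omega_e\mid\xi)\ge\beta^2.
$$
Sample $\mu_{t+s}$ and thin it one edge at a time. If the unthinned past is $\xi$, then $e$ is open after thinning with probability at least $\mu_t(\omega_e=1\mid\xi)$. By monotonicity, we can construct a sample of $\mu_t$ edge by edge beneath the thinned configuration. $\square$

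Write $P=\mu_{\varepsilon/2}$. For the rest of this section, a *ball* is a set $B_r(x)$ or $B_{r+1}(x)$ with $x$ in or adjacent to $\Lambda$. A list of balls is *isolated* in $\omega$ if none of them is connected to $\Lambda^c$ or to another ball of the list.

The following lemma controls the overlap between our disconnection events. It combines thinning, as in Aizenman et al. (1983), with the lower bound for multiterminal cuts of Dahlhaus et al. (1994). The balls need not be far apart.

LEMMA 2.3. *For every $\delta>0$ and all sufficiently large $r$, any fixed list of $m$ balls is isolated with $P$-probability at most $\delta^m$.*

PROOF. We may assume that the balls $B^1,\dots,B^m$ are disjoint subsets of $\Lambda$. Let $f_i(\omega)$ be the minimum number of open edges in $\partial Y$ over all $Y$ with $B^i\subset Y\subset\Lambda$.

Put $\eta=\varepsilon\beta^2/4$. Given $\omega$, its $\eta$-thinning separates $B^i$ from $\Lambda^c$ with probability at least $\eta^{f_i(\omega)}$. For $t\ge\varepsilon/4$, the thinning of $\mu_t$ dominates $\mu_0$ by Lemma 2.2(iv). Thus, by Jensen's inequality,
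$$
\eta^{\mu_t[f_i]}\le\mu_t[\eta^{f_i}]\le\mu_0(B^i\not\leftrightarrow\Lambda^c)\le\mu(B^i\not\leftrightarrow\infty).
$$
Uniform percolation now gives $\mu_t[f_i]\ge K(r)$, where $K(r)\to\infty$.

Let $A$ be the decreasing event that the list is isolated, and suppose that $\omega'\subset\omega$ lies in $A$. Let $Y_i$ be the union of the $\omega'$-clusters meeting $B^i$. These are disjoint subsets of $\Lambda$ whose boundaries are closed in $\omega'$. An edge lies in at most two of these boundaries, so $d_A\ge\frac12\sum_if_i$. Integrating Lemma 2.2(i) over $[\varepsilon/4,\varepsilon/2]$ gives $P(A)\le\exp(-\varepsilon K(r)m/8)$. $\square$

PROOF OF THEOREM 2.1. Put $a=1+\beta\varepsilon/4$. Choose $b,\theta,z,\gamma,\delta\in(0,1)$, in this order, so that
$$
b^a<\theta<\tfrac12<\tfrac12+z<b,\qquad (\tfrac12+z)z^{-\gamma}\le b,\qquad 2\delta^\gamma\le b.
$$
Then choose $r$ by Lemma 2.3. Let $S\subset\Lambda$ be nonempty.

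A *labeling* $\sigma$ of length $\ell=\ell(\sigma)\ge0$ is a list of balls $B^1,\dots,B^\ell$, each labeled left or right. Let $L_i$ be the union of $S$ and the left balls among the first $i$. Let $R_i$ be the union of $\Lambda^c$ and the right balls among the first $i$. Define
$$
A_\sigma=\{L_\ell\not\leftrightarrow R_\ell\},\qquad
m_\sigma=\#\{i:B^i\not\leftrightarrow L_{i-1}\cup R_{i-1}\},\qquad
w(\sigma)=P[z^{m_\sigma}\mathbf 1_{A_\sigma}].
$$
Call $\sigma$ *admissible* if $A_\sigma\ne\varnothing$ and $w(\sigma)\le(\frac12+z)^\ell$. The empty labeling is admissible, and its event is $\{S\not\leftrightarrow\Lambda^c\}$.

*Step 1: Admissible labelings are unlikely.* The balls counted by $m_\sigma$ form an isolated list. Hence $P(m_\sigma>\gamma\ell)\le2^\ell\delta^{\gamma\ell}\le b^\ell$. For admissible $\sigma$,
$$
P(A_\sigma)\le z^{-\gamma\ell}w(\sigma)+b^\ell\le2b^\ell.
$$
Since $A_\sigma$ is decreasing, Lemma 2.2(iii) gives
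$$
\mu_t(A_\sigma)\le4b^{a\ell}\qquad\text{for }t\in[3\varepsilon/4,\varepsilon]. \tag{2.1}
$$

*Step 2: Extending a labeling.* Let $\sigma$ be admissible of length $\ell$. Let $x_0,\dots,x_k$ be a path from $S$, stopped when it first reaches $\Lambda^c$. We claim that some ball $B$ centered on this path is *balanced*, meaning that both labelings $\sigma'$ obtained by appending $B$ satisfy $w(\sigma')\le(\frac12+z)w(\sigma)$. Points and balls lying midway between two sets are also used by Easo, Severo and Tassion (2025) and DERST (2026).

Let $Q$ be the probability measure with density $z^{m_\sigma}\mathbf 1_{A_\sigma}/w(\sigma)$ with respect to $P$. Put
$$
\mathcal L(B)=\{B\leftrightarrow L_\ell,\ B\not\leftrightarrow R_\ell\},\qquad
\mathcal R(B)=\{B\leftrightarrow R_\ell,\ B\not\leftrightarrow L_\ell\}.
$$
Appending $B$ as a left ball multiplies $w$ by
$$
Q(\mathcal L(B))+zQ(B\not\leftrightarrow L_\ell\cup R_\ell),
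$$
and the same formula holds for a right ball with $\mathcal R$ in place of $\mathcal L$. It therefore suffices to find $B$ with $Q(\mathcal L(B))\le\frac12$ and $Q(\mathcal R(B))\le\frac12$.

Consider the sequence
$$
B_r(x_0)\subset B_{r+1}(x_0)\supset B_r(x_1)\subset B_{r+1}(x_1)\supset\cdots\supset B_r(x_k).
$$
The event $\mathcal R$ is empty for the first term, and $\mathcal L$ is empty for the last. Let $B$ be the earliest term with $Q(\mathcal L(B))\le\frac12$. If it is the first term, it is balanced. Otherwise its predecessor $B'$ satisfies $Q(\mathcal L(B'))>\frac12$. One of $B,B'$ contains the other, so $\mathcal L(B')$ and $\mathcal R(B)$ are disjoint. Thus $Q(\mathcal R(B))<\frac12$, proving the claim.

*Step 3: An extremal labeling.* For $t\in[3\varepsilon/4,\varepsilon]$, set
$$
g(t)=\max_{\sigma\text{ admissible}}\log\big(\theta^{-\ell(\sigma)}\mu_t(A_\sigma)\big).
$$
By (2.1) and $b^a<\theta$, only finitely many labelings can attain the maximum on this interval, and
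$$
\log\mu_t(S\not\leftrightarrow\Lambda^c)\le g(t)\le\log4. \tag{2.2}
$$
Thus $g$ is Lipschitz. For almost every $t$, we have $g'(t)=-\Delta_t(A_\sigma)$ for any maximizer $\sigma$.

Fix $t$ and a maximizer $\sigma$ of length $\ell$, and let $B$ be balanced for $\sigma$. Each of the two extensions $\sigma'$ is admissible or has an empty event. By maximality, $\mu_t(A_{\sigma'})\le\theta\mu_t(A_\sigma)$. Consequently,
$$
\mu_t(B\leftrightarrow L_\ell\text{ and }B\leftrightarrow R_\ell\mid A_\sigma)\ge1-2\theta. \tag{2.3}
$$
Let $J$ be the set of edges of $F$ with both ends in $B$. On the event in (2.3), opening $J$ joins $L_\ell$ to $R_\ell$. Indeed, follow a path inside $B$ from a vertex connected to $L_\ell$ to one connected to $R_\ell$, stopping if it reaches $\Lambda^c\subset R_\ell$. By Lemma 2.2(ii),
$$
\sum_{e\in J}\Delta_t(A_\sigma,e)\ge(1-2\theta)\beta^{DN},\qquad\text{where }N=\max_x|B_{r+1}(x)|. \tag{2.4}
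$$

By Menger's theorem, there are $\kappa(S)$ edge-disjoint paths from $S$ to $\Lambda^c$. Choose a balanced ball on each. A vertex lies on at most $D$ of the paths, so an edge lies in at most $DN$ of the chosen balls, counted with multiplicity. Summing (2.4), we obtain $\Delta_t(A_\sigma)\ge c_1\kappa(S)$, with $c_1>0$ independent of $S$, $\Lambda$ and $t$.

Hence $g(\varepsilon)\le\log4-c_1\varepsilon\kappa(S)/4$. By (2.2),
$$
\nu(S\not\leftrightarrow\Lambda^c)\le\mu_\varepsilon(S\not\leftrightarrow\Lambda^c)\le4e^{-c_1\varepsilon\kappa(S)/4}.
$$
Let $\Lambda\uparrow V$. Uniform percolation and finite energy give $\inf_x\nu(x\leftrightarrow\infty)\ge\inf_x\mu(x\leftrightarrow\infty)>0$, so the factor 4 can be removed by decreasing the constant in the exponent. $\square$

**3. Counting connected sets.** There are too many possible clusters to sum Theorem 2.1 over all of them. We will show that each large connected set contains a member of a much smaller family, and that a neighborhood of this member still needs a large cutset.

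In this section $G$ is transitive. Write $v(r)=|B_r(o)|$, and let $X^r$ be the set of vertices within distance $r$ of $X$. We use two known facts.

- Either $v(r)\asymp r$, or $v(r)\asymp r^2$, or $v(r)\ge cr^3$. The last case holds exactly when $G$ is transient [Woess (2000), Section 5].
- For finite nonempty $Y$, we have $|\partial Y|\ge c|Y|/R$, where $R$ is the least radius with $v(R)\ge2|Y|$. This is due to Coulhon and Saloff-Coste (1993) for groups; see Lyons, Morris and Schramm (2008) for transitive graphs.

Assume that the growth is not linear. Then $|Y|\le C|\partial Y|^2$ for all finite $Y$, and $|Y|\le C|\partial Y|^{3/2}$ if $G$ is transient. We also have $v(r+s)\le v(r)v(s)$. Taking four disjoint copies of a set shows that $\Phi(n)\le4\Phi(n/4)$. Finally, $\kappa$ is increasing, subadditive and submodular, because $|\partial(Y\cup Y')|+|\partial(Y\cap Y')|\le|\partial Y|+|\partial Y'|$.

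PROPOSITION 3.1. *For every $\delta>0$ there are $r$ and $c>0$ such that, for all large $n$, there exist $h\ge c\Phi(n)$ and a family $\mathcal X$ of finite vertex sets with the following properties:*

(i) $|\mathcal X|\le e^{\delta h}$;

(ii) *each $X\in\mathcal X$ satisfies $|X|\le\delta h$ and $\kappa(X^r)\ge h$;*

(iii) *each connected set $A\ni o$ with $|A|\ge n$ contains a member of $\mathcal X$.*

For real $k\ge1$, put $\rho(k)=\lceil k^{3/4}\rceil$ if $G$ is transient, and $\rho(k)=\lceil k^{5/4}\rceil$ otherwise. In both cases there is $C_1=C_1(G)$ such that
$$
\log v(\rho(k))\le C_1k^{3/4},\qquad
\frac{D|Y|}{\rho(k)}\le C_1k^{3/4}\quad\text{for finite }Y\text{ with }|\partial Y|\le2k. \tag{3.1}
$$

LEMMA 3.2. *Let $T_1,\dots,T_m$ be finite sets at mutual distances greater than $2\rho(k)$. If $Y$ is finite and $|\partial Y|\le2k$, then*
$$
\sum_i\kappa(T_i\cap Y)\le|\partial Y|+C_1k^{3/4}.
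$$

PROOF. For some integer $0\le j<\rho(k)$, at most $|Y|/\rho(k)$ vertices of $Y$ are at distance exactly $j$ from $\bigcup_iT_i$. The sets $Y\cap T_i^j$ are disjoint. An edge leaving one of them either belongs to $\partial Y$ or starts at one of these vertices. Their boundaries thus have total size at most $|\partial Y|+D|Y|/\rho(k)$, and (3.1) applies. $\square$

We first treat paths. The construction resembles the embedded binary trees used in multiscale percolation arguments, for example by Ráth (2015).

LEMMA 3.3. *For every $\delta>0$ there are $r$ and $k_0$ such that, for every $k\ge k_0$, there exist an integer $L$ and families $\mathcal P_k(x)$ of subsets of $B_L(x)$, for $x\in V$, with the following properties:*

(i) $v(L)\le e^{\delta k}$ *and* $|\mathcal P_k(x)|\le e^{\delta k}$;

(ii) *each $X\in\mathcal P_k(x)$ satisfies $|X|\le\delta k$ and $\kappa(X^r)\ge k$;*

(iii) *each path from $x$ to a vertex outside $B_L(x)$ contains a member of $\mathcal P_k(x)$.*

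*If $G$ is transient, we may also require $L\le\delta k$.*

PROOF. For $r\ge1$, put $K=\kappa(B_r(o))$ and
$$
k_i=2^iK,\qquad \rho_i=2\rho(k_i)+2r+1,\qquad L_0=0,\qquad L_{i+1}=2L_i+\rho_i.
$$
The only *pattern* of level 0 at $x$ is $\{x\}$. A pattern of level $i+1$ at $x$ is a union $X_1\cup X_2$, where $X_1$ has level $i$ at $x$, the set $X_2$ has level $i$ at a vertex whose distance from $X_1$ is $\rho_i$, and $\operatorname{dist}(X_1,X_2)\ge\rho_i$. A pattern $X$ of level $i$ at $x$ has $2^i$ points, lies in $B_{L_i}(x)$ and satisfies $\kappa(X^r)\le k_i$.

Every path from $x$ that ends outside $B_{L_i}(x)$ contains a pattern of level $i$ at $x$. For the inductive step, take a path ending outside $B_{L_{i+1}}(x)$ and find $X_1$ on it. Let $y$ be its last vertex within distance $\rho_i$ of $X_1$. From $y$ onward, the path stays at distance at least $\rho_i$ from $X_1$, and it ends outside $B_{L_i}(y)$. It therefore contains a suitable $X_2$.

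Let $N_i$ be the number of patterns of level $i$ at a vertex, and let $m_i$ be the least value of $\kappa(X^r)$ among them. Then
$$
N_{i+1}\le2^iv(\rho_i)N_i^2,\qquad m_{i+1}\ge2m_i-C_1k_i^{3/4}.
$$
The second inequality is Lemma 3.2 with $k=k_i$, applied to a set $Y$ attaining $\kappa(X_1^r\cup X_2^r)$.

Since $v(r)\le CK^2$, (3.1) gives $\log(2^iv(\rho_i))\le Ck_i^{3/4}$. If $G$ is transient, then $r\le CK^{1/2}$, so also $\rho_i\le Ck_i^{3/4}$. These constants depend only on $G$. Thus each of the sequences
$$
\log N_i,\qquad \log v(L_i),\qquad k_i-m_i,
$$
and also $L_i$ in the transient case, satisfies $u_0=0$ and $u_{i+1}\le2u_i+Ck_i^{3/4}$. Dividing by $k_{i+1}$ and summing gives $u_i\le C'K^{-1/4}k_i$.

Take $r$, and hence $K$, sufficiently large. For $k\ge k_0:=K$, choose $i$ with $2k\le k_i<4k$. Then $L=L_i$ and the patterns of level $i$ have all the stated properties. $\square$

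The next lemma confines the patterns that add little to the cutset of a given set.

LEMMA 3.4. *Suppose that $C_1k^{3/4}\le k/4$, and let $S$ be finite. Let $T_1,\dots,T_m$ be finite sets at mutual distances greater than $2\rho(k)$, with*
$$
\kappa(T_i)\ge k,\qquad \kappa(S\cup T_i)\le\kappa(S)+k/8.
$$
*Then some finite set $M$ with $|\partial M|\le3\kappa(S)$ meets every $T_i$.*

PROOF. Choose finite sets $Y_i\supset S\cup T_i$ with $|\partial Y_i|\le\kappa(S)+k/8$. Choose $I\subset\{1,\dots,m\}$ to maximize
$$
\sum_{j=1}^m\kappa\Big(T_j\cap\bigcup_{i\in I}Y_i\Big)-\frac{k|I|}2,
$$
and put $M=\bigcup_{i\in I}Y_i$. If $M$ missed $T_j$, adding $j$ to $I$ would increase this quantity. So $M$ meets every $T_j$.

For $i\in I$, let $Z_i$ be the set of vertices of $Y_i$ that lie in no other $Y_j$ with $j\in I$. Removing $i$ does not increase the maximized quantity, so subadditivity gives $\sum_j\kappa(T_j\cap Z_i)\ge k/2$. By Lemma 3.2, $|\partial Z_i|\ge k/4$.

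Let $M_s$ be the set of vertices lying in at least $s$ of the sets $Y_i$, $i\in I$. We claim that
$$
\sum_{s\ge1}|\partial M_s|\le\sum_{i\in I}|\partial Y_i|,\qquad
\sum_{i\in I}|\partial Z_i|+\sum_{s\ge3}|\partial M_s|\le\sum_{i\in I}|\partial Y_i|. \tag{3.2}
$$
Consider an edge whose ends lie in $a$ and $b$ of the sets, where $a\le b$. It contributes at least $b-a$ to each right side, and exactly $b-a$ to the first left side. Its contribution to the second left side is:

- at most $b-a$, if neither $a$ nor $b$ equals 1;
- 1, if $(a,b)=(0,1)$;
- $1+(b-2)$, if $a=1<b$;
- the same as its contribution to the right side, if $a=b=1$.

This proves (3.2).

For $1\le s\le|I|$ we have $M_s\supset S$, and hence $|\partial M_s|\ge\kappa(S)$. The second inequality in (3.2) gives $k|I|/4\le2\kappa(S)+k|I|/8$. The first then gives $|\partial M|\le\kappa(S)+k|I|/8\le3\kappa(S)$. $\square$

We now collect patterns greedily. The encoding follows the fingerprint method of Kleitman and Winston (1982). Fingerprints are also used in percolation by Diskin, Lichev, Radhakrishnan, Sudakov and Verhoeven (2026).

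PROOF OF PROPOSITION 3.1. Apply Lemma 3.3 with $\delta_1=\delta/54$. We will increase $k_0$ as needed, independently of $n$. Since $\Phi(n)\le Dn$, we may set
$$
k=k_0+\frac1{4\delta_1}\log\frac{Dn}{\Phi(n)}\ge k_0,\qquad
h=\frac{ne^{-4\delta_1k}}{12}=\frac{e^{-4\delta_1k_0}}{12D}\,\Phi(n).
$$
For large $n$ we have $k\le h$ and $v(L)<n$, because $\Phi(n)\ge c\sqrt n$. For finite $S$, define
$$
W(S)=\{x:\kappa(S\cup X^r)\le\kappa(S)+k/8\text{ for some }X\in\mathcal P_k(x)\}.
$$
By submodularity, $W(S)$ increases with $S$. We claim that
$$
\kappa(S)<h\quad\Longrightarrow\quad|W(S)|<n/2. \tag{3.3}
$$

Let $W'$ be a finite subset of $W(S)$, and put $L'=L+r+\rho(k)$. Choose a maximal subset of $W'$ whose points are at mutual distances greater than $2L'$. Apply Lemma 3.4 to the $r$-neighborhoods of patterns witnessing that these points belong to $W(S)$. We obtain a finite set $M$ with $|\partial M|<3h$ such that every point of $W'$ is within distance $3L'$ of $M$.

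Since $3h\le\Phi(n)/4\le\Phi(n/4)$, we have $|M|<n/4$. If $k_0$ is large, Lemma 3.3(i) and (3.1) give $v(3L')\le e^{4\delta_1k}$. Therefore
$$
|W'|\le|M|+|\partial M|\,v(3L')<n/2,
$$
which proves (3.3).

Let $A\ni o$ be connected with $|A|\ge n$. Start from $S_0=\varnothing$ and a list containing only $o$. As long as $\kappa(S_j)<h$, perform the following steps.

1. Append to the list, in a fixed order, the unlisted vertices that lie in or adjacent to $W(S_j)$.
2. Let $x_j$ be the earliest listed vertex in $A\setminus W(S_j)$. It exists by (3.3) and the connectedness of $A$.
3. Choose $X_j\in\mathcal P_k(x_j)$ with $X_j\subset A$, which is possible since $|A|>v(L)$. Put $S_{j+1}=S_j\cup X_j^r$.

Each round increases $\kappa$ by more than $k/8$, so there are at most $m:=9h/k$ rounds. The output $X=\bigcup_jX_j$ lies in $A$ and satisfies $\kappa(X^r)\ge h$ and $|X|\le9\delta_1h$. Let $\mathcal X$ be the family of all possible outputs.

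The sets $W(S_j)$ increase, so by (3.3) the list never has more than $Dn$ entries. Moreover $x_j\in W(S_{j+1})$, so the positions of the $x_j$ in the list strictly increase. The run can therefore be reconstructed from the set of these positions and the successive choices of patterns. Since $n/m=\frac43ke^{4\delta_1k}$, for large $k_0$ we get
$$
|\mathcal X|\le\Big(\frac{eDn}m\Big)^me^{\delta_1km}\le e^{6\delta_1km}=e^{\delta h}.\qquad\square
$$

**4. Finite clusters and anchored expansion.** The hypotheses of the next theorem were checked for the random-cluster model in the proof of Theorem 1.1. It therefore contains Theorem 1.2 and Corollary 1.3.

THEOREM 4.1. *Let $G$ be transitive, let $\mu$ and $\nu$ be as in Theorem 2.1, and suppose that $\nu$ also has finite energy. Then the conclusions of Theorem 1.2 and Corollary 1.3 hold with $\nu$ in place of $\phi_p$.*

Take $\alpha$ small enough for both measures, and put $\beta=\alpha/3$ and $\eta=\varepsilon\beta^2/2$. Let $\omega$ have law $\nu$, let $\omega'$ be its $\eta$-thinning, and let $\mathbf P$ be their joint law. Let $\mathcal K$ be the union of the infinite clusters of $\omega'$. As before, $H$ is the cluster of $o$ in $\omega$.

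The following lemma adapts a sprinkling argument of Hutchcroft (2023), which is also used in DERST (2026).

LEMMA 4.2. *For every $r$ there are $C,c>0$ such that, for all $j\ge0$,*
$$
\mathbf P(|H|<\infty,\ |H\cap\mathcal K^r|\ge j)\le Ce^{-cj}.
$$

PROOF. Condition on $\omega'$. Given also the $\omega$-states of any other edges, an edge is open in $\omega$ with probability at least $\alpha\eta$.

Partition $V$ into at most $v(2r)$ classes so that the balls of radius $r$ about the points of each class are disjoint. Fix a class, and consider the balls $B_r(y)$ with $y\in\mathcal K$ in that class.

Explore $H$ one edge at a time. When the exploration first reaches one of these balls, no edge with both ends in that ball has been examined. At that moment, examine a geodesic from the entry point to the center. With conditional probability at least $(\alpha\eta)^r$ it is open, in which case $H$ is infinite. Hence the probability that $H$ is finite and meets at least $i$ of these balls is at most $(1-(\alpha\eta)^r)^i$.

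If $|H\cap\mathcal K^r|\ge j$, then $H$ meets at least $j/(v(r)v(2r))$ such balls for some class. A union bound over the classes completes the proof. $\square$

PROOF OF THEOREM 4.1. If $G$ had linear growth, infinitely many of the disjoint cutsets $\partial B_r(o)$ would have bounded size. Finite energy would then prevent $\mu$ from percolating. So the results of Section 3 apply, and $\Phi(n)\ge c\sqrt n$.

*Volume.* Thinning preserves stochastic domination. By Lemma 2.2(iv), the law of $\omega'$ is thus $\varepsilon/2$-above $\mu$. Theorem 2.1 provides $c_0\in(0,1)$ such that
$$
\mathbf P(S\cap\mathcal K=\varnothing)\le e^{-c_0\kappa(S)}\qquad\text{for all finite }S. \tag{4.1}
$$
Take $r$, $h$ and $\mathcal X$ from Proposition 3.1 with $\delta=c_0/8$.

Suppose that $H$ is finite and contains some $X\in\mathcal X$. Put $X_0=X\setminus\mathcal K^r$, so that $X_0^r$ misses $\mathcal K$. If $|H\cap\mathcal K^r|<h/(2Dv(r))$, then subadditivity gives $\kappa(X_0^r)\ge h/2$. There are at most $e^{2\delta h}$ subsets of members of $\mathcal X$. By (4.1) and Lemma 4.2,
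$$
\nu(H\text{ is finite and contains a member of }\mathcal X)\le e^{2\delta h-c_0h/2}+Ce^{-ch}\le C'e^{-c'h}. \tag{4.2}
$$
By Proposition 3.1(iii), this proves the first bound of Theorem 1.2 for large $n$. Since $\nu(|H|<\infty)<1$, a smaller constant works for all $n$.

*Radius.* Suppose that $G$ is transient. Apply Lemma 3.3 with the same $\delta$ and with $k=n$ large, so that $L<n$. A cluster reaching distance $n$ from $o$ contains a member of $\mathcal P_n(o)$. The proof of (4.2) applies with $\mathcal X=\mathcal P_n(o)$ and $h=n$, and gives the second bound.

*Anchored isoperimetry.* We use Pete's argument from the appendix to Chen and Peres (2004); see also Pete (2008). Let $A\ni o$ have $n$ vertices, and let $J\subset\partial A$. Closing the edges of $J$ and using finite energy, we obtain
$$
\nu(A\text{ is connected in }H,\ \partial_HA=J)\le\alpha^{-|J|}\,\nu(H\text{ has vertex set }A).
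$$
Sum over $A$ and over $J$ with $|J|\le u$, where $0<u\le Dn$. The probability that some such $A$ has $|\partial_HA|\le u$ is then at most
$$
\Big(\frac{eDn}{\alpha u}\Big)^u\nu(|H|=n)\le\Big(\frac{eDn}{\alpha u}\Big)^ue^{-c\Phi(n)}. \tag{4.3}
$$
Take $u=c_2\Phi(n)/\log(eDn/\Phi(n))$ with $0<c_2<1$. The logarithm of the first factor in (4.3) is at most
$$
c_2\big(2+\log(1/(\alpha c_2))\big)\Phi(n).
$$
For small $c_2$, the bound (4.3) is therefore at most $e^{-c\Phi(n)/2}$. These bounds are summable, so the Borel–Cantelli lemma gives the inequality in Corollary 1.3.

If $G$ is nonamenable, then $\Phi(n)\ge cn$, and hence $\imath_E^*(H)>0$. Virág (2000) proved that this implies positive lower speed on any graph of bounded degree.

If $G$ is transient, then $\Phi(n)\ge cn^{2/3}$. Thus, a.s. on the event that $H$ is infinite, there is a random $c_3>0$ such that $|\partial_HA|\ge c_3|A|^{3/5}$ for all finite $A\ni o$ that are connected in $H$. By Thomassen (1992), a bounded degree graph satisfying such an inequality with an exponent greater than $1/2$ is transient. $\square$
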